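\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ccl}{C_{\rm cl}}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\newcommand{\n}{\mathbf n}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title{Sieber-Richter pairs and weak localization\\ on compact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

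\begin{abstract}
\noindent
The semiclassical explanation of universality in quantum chaos assumes that, apart from the diagonal, only partner orbits survive in double sums over trajectories. We prove this for the first quantum correction to time correlation functions on an individual compact hyperbolic surface. At wave number $k$ the correction appears at the time $2\ln k$, and we compute it for every surface. If the surface has no hidden symmetries, it comes from Sieber-Richter pairs alone and tends to the random matrix value, in each of Dyson's three symmetry classes. For almost every surface of genus at least three the formula holds with a power saving up to the time $(2+\eta_0)\ln k$ for some $\eta_0>0$. On every arithmetic surface further pairs contribute at the same order.
\end{abstract}

\section{Introduction}

Semiclassical theory expresses the fluctuations of a chaotic quantum system through double sums over classical orbits. In the spectral form factor $K(\tau)=2\tau-2\tau^2+\dots$ of a time-reversal invariant system, the first term comes from Berry's diagonal approximation \cite{Be}. Sieber and Richter \cite{SR} obtained the second from pairs of orbits which run through one loop in opposite directions, and higher encounters give the whole series \cite{Mu}. The same pairs, formed from open trajectories, account for \emph{weak localization}, the leading interference correction to classical transport \cite{RS}. Aleiner and Larkin \cite{AL} had predicted that this correction sets in at twice the Ehrenfest time.

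These calculations make two claims. The first is that partner orbits exist and have the expected action differences. For hyperbolic surfaces this was proved by Huynh and Kunze \cite{HK}. The second is that all other pairs with small action difference cancel, although they are far more numerous. This cannot follow from hyperbolicity alone, since arithmetic surfaces do not behave universally \cite{BGGS}.

In this paper we prove the second claim, and evaluate the Sieber-Richter sum, for the correlation function
\begin{equation}\label{Ck}
C_k(t)=\sum_{i,j}h(r_i/k)\,h(r_j/k)\,e^{it(r_i-r_j)}\,(A_1)_{ij}(A_2)_{ji}.
\end{equation}
Here $\frac14+r_j^2$ are the Laplace eigenvalues of a compact hyperbolic surface, possibly twisted by a unitary representation, $h$ is a smooth cutoff, and $A_1,A_2$ are observables whose symbols $f_1,f_2$ have mean zero. The Ehrenfest time is $\ln k$. For a surface without hidden symmetries our result is
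\begin{equation}\label{main}
C_k(t)=N_k\,\Ccl(t)+\frac{k\|h\|_2^2}{2\pi}\big(\nu V+o(1)\big),\qquad
V=\int_\R\int f_1(\varphi_\tau x)f_2(\iota x)\,dm(x)\,d\tau .
\end{equation}
In this formula $N_k\asymp k^2$ is the weighted number of levels, $\Ccl$ is the classical correlation function of the geodesic flow $\varphi_t$, $m$ is the Liouville measure, and $\iota$ is time reversal. The constant $\nu$ is $1$, $0$ or $-1$ in the orthogonal, unitary or symplectic class. For \emph{every} such surface, \eqref{main} holds at $t=2\ln k+s$ when first $k\to\infty$ and then $s\to+\infty$, whereas the second term disappears for $s\to-\infty$. For almost every surface of genus at least three, \eqref{main} holds whenever $t-2\ln k\to\infty$ and $t\le(2+\eta_0)\ln k$. Neither statement involves an average over surfaces or over time.

The second term in \eqref{main} is $\nu V/T_H$ per level, where $T_H$ is the Heisenberg time. This is the random matrix prediction; see \cite{BP,Yan}, and \cite{GW} for a heuristic derivation of the corresponding term in the fidelity amplitude from Sieber-Richter pairs. To see how it reflects level statistics, take $A_1=A_2$ self-adjoint in the orthogonal class and put $V_0=\int_\R\Ccl$. In the usual model \cite{EF}, the terms $i=j$ of \eqref{Ck} give $(V_0+V)/T_H$ per level, and the terms $i\ne j$ give $(K(t/T_H)-1)V_0/T_H$. Thus \eqref{main} is the value belonging to a rigid spectrum, $K(0+)=0$, and not to a Poisson spectrum, $K=1$. We stress that our times are logarithmic. We do not prove the expansion of $K(\tau)$ itself.

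Earlier rigorous work on the quantum evolution on hyperbolic surfaces includes Egorov's theorem up to the Ehrenfest time \cite{DJ} and further comparisons with the classical flow \cite{AZ,GH,Han}. The diagonal approximation for eigenvalue statistics has been justified after averaging over random surfaces \cite{Ru,Na}. For the modular surface, Luo and Sarnak \cite{LS} computed the variance of diagonal matrix elements by arithmetic methods and found a non-universal factor. We know of no earlier proof that Sieber-Richter pairs give the off-diagonal part of a quantum quantity for a fixed chaotic system.

The proof rests on a geometric observation. Two trajectories with common endpoints differ by a closed geodesic $\delta$, and their lengths are equal exactly when the positions of the endpoints along $\delta$ are matched by a \emph{square root} $M$ of $\delta$ in the isometry group of the plane. Sieber-Richter pairs are those for which $M$ lies in the fundamental group $\Gamma$. By theorems of Ratner and Shah, the other pairs cancel unless $M$ commensurates $\Gamma$. This use of the commensurator is modelled on \cite{BSZ}.

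Section \ref{prel} fixes notation and states the results which we quote. In section \ref{wl}, theorem \ref{thmA} gives the correction for every surface and theorem \ref{thmB} identifies the random matrix value. Theorem \ref{thmC} shows exactly when other pairs contribute, and theorem \ref{thmD} treats longer times.

\section{Preliminaries}\label{prel}

We write $\br\sigma=1+|\sigma|$. The norm $\|F\|$ of a function is its supremum plus its Lipschitz constant. The constants $C,c>0$ may change from line to line.

\subsection{The geodesic flow and the commensurator}

Identify $T^1\Hy$ with $G={\rm PSL}(2,\R)$ and put
\[
a_t=\mat{e^{t/2}}00{e^{-t/2}},\qquad b_t=\mat1t01,\qquad c_t=\mat10t1,
\]
\[
d_t=\mat{\cos\frac t2}{\sin\frac t2}{-\sin\frac t2}{\cos\frac t2},\qquad
e_t=\mat{\cosh\frac t2}{\sinh\frac t2}{\sinh\frac t2}{\cosh\frac t2}.
\]
Then $c_ua_t=a_tc_{ue^t}$, $b_ua_t=a_tb_{ue^{-t}}$, and
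\begin{equation}\label{ep}
a_pd_{\pm\pi/2}=d_{\pm\pi/2}\,e_{\pm p},\qquad
e_p=c_{\tanh(p/2)}\,b_{(\sinh p)/2}\,a_{2\ln\cosh(p/2)}.
\end{equation}
Let $\Gamma\subset G$ be discrete, cocompact and torsion free, $Y=\Gamma\backslash\Hy$ and $X=\Gamma\backslash G$. Let $m$ be the invariant probability measure on $X$, $\varphi_t(x)=xa_t$ and $\iota x=xd_\pi$.

For $\delta\in\Gamma\setminus\{e\}$ write $\delta=g_0a_\ell g_0^{-1}$ with $\ell=\ell(\delta)>0$. Let $\ell_0(\delta)$ be the length of a generator of the centralizer $\Gamma_\delta$, and let $\ell_*=\min_\delta\ell(\delta)$. In the Fermi coordinates $(u,p)$ of the axis of $\delta$, the metric is $du^2+\cosh^2u\,dp^2$ and $\delta(u,p)=(u,p+\ell)$. For $\pm u>0$, the unit vector at $(u,p)$ pointing away from the axis is
\begin{equation}\label{normal}
\n(u,p)=x_\pm\,e_{\pm p}\,a_{|u|},\qquad x_\pm=g_0d_{\pm\pi/2}.
\end{equation}
The element $\delta$ has exactly two square roots in ${\rm Isom}(\Hy)={\rm PGL}(2,\R)$, namely
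\[
M(u,p)=(\epsilon u,\,p+\ell/2),\qquad\epsilon=\pm1 .
\]
If $\delta$ is written as a matrix of positive trace, they are represented by $\delta+\epsilon\,{\rm Id}$. Put $(S,T)=(\sinh\frac\ell4,\cosh\frac\ell4)$ for $\epsilon=1$ and $(S,T)=(\cosh\frac\ell4,\sinh\frac\ell4)$ for $\epsilon=-1$. With the determinant normalized to $\epsilon$, the absolute trace of $M$ is $\tr M=2T$.

\begin{definition}[Hidden symmetries]
The commensurator $\Lambda$ is the group of all isometries $M$ of $\Hy$ such that $\Gamma\cap M^{-1}\Gamma M$ has finite index in $\Gamma$. We say that $Y$ has \emph{no hidden symmetries} if $\Lambda=\Gamma$.
\end{definition}

\begin{lemma}\label{generic}
Almost every surface of genus $\mathsf g\ge3$ has no hidden symmetries.
\end{lemma}

\begin{proof}
This is well known. Only countably many surfaces are arithmetic. For the others $[\Lambda:\Gamma]<\infty$ by Margulis' theorem \cite[Ch.~IX]{Ma}. If $\Lambda\ne\Gamma$, then $Y$ covers the orbifold $O=\Lambda\backslash\Hy$ with degree at least two. Let $O$ have $n_1$ cone points and $n_2$ corners, and write $\mathsf e$ for the Euler characteristic. By \cite[Ch.~13]{Th}, the Teichm\"uller space of $O$ has dimension
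\[
-3\mathsf e(|O|)+2n_1+n_2\le\mathsf e(|O|)-4\mathsf e(O)\le4\mathsf g-2<6\mathsf g-6 .
\]
There are only countably many topological types of coverings.
\end{proof}

\subsection{The quantum correlation function}

Let $\chi:\Gamma\to{\rm U}(n)$ be a representation and put
\[
\nu(\chi)=\dim({\rm Sym}^2\chi)^\Gamma-\dim(\wedge^2\chi)^\Gamma .
\]
For irreducible $\chi$ this is $1$, $0$ or $-1$ according to whether $\chi$ is real, complex or quaternionic. The Laplacian $\Delta\ge0$ acts on functions $\psi:\Hy\to\mathbb C^n$ with $\psi(\gamma z)=\chi(\gamma)\psi(z)$. Fix a real function $h\in C_c^\infty(]0,\infty[)$. Let $U$ act by $h(r/k)e^{-itr}$ on the eigenspace with eigenvalue $\frac14+r^2$, $r>0$, and by zero on the others.

An \emph{observable} is a properly supported scalar classical pseudodifferential operator of order zero on $\Hy$ which commutes with $\Gamma$ and whose principal symbol $f\in C^\infty(X)$ satisfies $\int f\,dm=0$. An example is multiplication by a smooth function on $Y$ of mean zero. For observables $A_1,A_2$ with symbols $f_1,f_2$, the function \eqref{Ck} is $C_k(t)=\tr(A_1UA_2U^*)$. Put
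\[
\Ccl(t)=\int_X(f_1\circ\varphi_t)f_2\,dm,\qquad N_k=\frac{n|Y|}{2\pi}\int h(r/k)^2\,r\,dr .
\]
We shall study the normalized quantum correction
\[
\D_k(s)=k^{-1}\big(C_k(t)-N_k\Ccl(t)\big),\qquad t=2\ln k+s .
\]

\subsection{Some equidistribution results}

There is $\kappa\in\,]0,1[$ such that for Lipschitz functions $f,f'$ on $X$ with $\int f\,dm=0$,
\begin{equation}\label{mix}
\Big|\int f(xg)f'(x)\,dm\Big|\le C\|g\|^{-\kappa}\|f\|\|f'\|,\qquad
\Big|\frac1D\int_0^Df(xc_u)\,du\Big|\le CD^{-\kappa}\|f\|.
\end{equation}
These are the estimates of \cite{Ra1,Bu}, transferred to Lipschitz norms by smoothing. The constants are controlled by the spectral gap and the injectivity radius, and are locally uniform on Teichm\"uller space. For a finite-dimensional unitary representation $\pi$ of $\Gamma$, the prime geodesic theorem \cite{He} states that
\begin{equation}\label{pgt}
\sum_{\{\beta\}\ne\{e\},\ \ell(\beta)\le L}\ell_0(\beta)\tr\pi(\beta)=\big(\dim\pi^\Gamma+o(1)\big)e^L .
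\end{equation}
Here and below, braces denote conjugacy classes under $\Gamma$.

Let $M$ be any isometry of $\Hy$, with orientation $\epsilon=\pm1$. It acts on $T^1\Hy=G$, and $M(xg)=(Mx)g^\epsilon$, where $g^+=g$ and $g^-$ is obtained by changing the signs of the off-diagonal entries. Accordingly we let $G$ act on $X\times X$ by $(x_1,x_2)g=(x_1g,x_2g^\epsilon)$. For $M\in\Lambda$, let $m_M$ be the image of the invariant probability measure of $(\Gamma\cap M^{-1}\Gamma M)\backslash G$ under $x\mapsto(\Gamma x,\Gamma Mx)$. For $M\notin\Lambda$ let $m_M=m\otimes m$. For $y=(\Gamma x,\Gamma Mx)$ define
\[
E(y,R)=\sup\Big\{\Big|\int_I\big(F(yc_ua_R)-m_M(F)\big)du\Big|\ :\ I\subset[-1,1]\text{ an interval},\ \|F\|\le1\Big\}.
\]

\begin{theorem}[Ratner, Shah]\label{shah}
For every such $y$ we have $E(y,R)\to0$ as $R\to\infty$.
\end{theorem}

Indeed, $\{(g,g^\epsilon)\}$ is a maximal connected subgroup of $G\times G$. By Ratner's orbit closure theorem \cite{Ra2}, the orbit $yG$ is therefore dense unless it is closed of finite volume, which means $M\in\Lambda$. By \cite[Theorem 1.4]{Sh}, expanding translates of an absolutely continuous measure on $\{yc_u\}$ converge to the homogeneous measure on $\overline{yG}$. Uniformity in $I$ and $F$ follows by compactness.

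\begin{lemma}\label{curves}
For $L>0$ and $R\ge0$,
\[
\Big|\int_0^{L}F(y\,e_{\pm p}\,a_R)\,dp-L\,m_M(F)\Big|\le Ce^{CL}\|F\|\big(E(y,R)^{1/2}+e^{-R}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{ep}, $e_{\pm p}a_R=c_u\,a_R\,b_{O(e^{L-R})}\,a_{2\ln\cosh(p/2)}$ with $u=\pm\tanh(p/2)$. Dropping the factor $b$ costs $O(e^{CL-R}\|F\|)$. Take $u$ as the variable of integration and cut its range into $O(E^{-1/2})$ intervals of length at most $E^{1/2}$. On each of them freeze the last factor and the density $dp/du$. Now apply the definition of $E$ and the invariance of $m_M$.
\end{proof}

\section{Sieber-Richter pairs and weak localization}\label{wl}

Throughout this section $k$ is large and $t=2\ln k+s$ with $|s|\le\frac12\ln k$. Estimates are uniform in $s$ and $\delta$. Put
\[
\mu(\lambda)=\frac{h(\lambda)\lambda^{1/2}}{2\pi^{3/2}},\qquad
\phi(\sigma)=\int\mu(\lambda)e^{i\lambda\sigma}d\lambda,\qquad
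q(\eta)=\frac1{8\pi^2}\int h(\lambda)^2\lambda\cos(\lambda\eta)\,d\lambda ,
\]
and fix $\varepsilon_0\in\,]0,1[$ with $2\varepsilon_0<\frac{\ell_*}4\tanh\frac{\ell_*}4$.

\subsection{Pairs of trajectories}

For $z\ne w$ in $\Hy$ let $\rho=d(z,w)$. Let $\xi_1$ be the final and $\xi_2$ the initial unit tangent vector of the geodesic from $w$ to $z$.

\begin{lemma}\label{kernel}
We have $C_k(t)=\sum_{\{\delta\}}\tr\chi(\delta)\,I(\delta)+O(k^{1/4})$, where
\begin{align}
I(\delta)&=\int_{\Gamma_\delta\backslash\Hy}\int_{\Hy}K_1(z,w)K_2(\delta z,w)\,dw\,dz,\notag\\
K_j(z,w)&=k^{3/2}e^{-t/2}\int e^{\pm ik\lambda(\rho-t)}\alpha_j(\xi_j,\rho,\lambda)\,d\lambda ,\label{Kj}
\end{align}
with the sign $+$ for $j=1$ and $-$ for $j=2$. The amplitudes $\alpha_j$ are bounded on $X\times\R^2$ with all derivatives, are supported in $\{|\rho-t|\le\varepsilon_0,\ \lambda\in{\rm supp}\,h\}$, and satisfy $\alpha_j(\xi,t,\lambda)=\mu(\lambda)f_j(\xi)+O(1/k)$ in $C^\infty$.
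\end{lemma}

\begin{proof}
The Hilbert-Schmidt norm of $U$ is $O(k)$, so we may change $U$ by $O(k^{-3/4})$ in this norm. We may also assume that the kernels of $A_1,A_2$ are supported within distance $\varepsilon_0/2$ of the diagonal, because smoothing operators contribute $O(k^{-\infty})$ to $C_k(t)$.

Obtain $h_k$ from $h(\cdot/k)$ by cutting off its Fourier transform smoothly to $[-1,1]$, with a cutoff equal to $1$ near $0$. Then $h_k-h(\cdot/k)=O(k^{-\infty})$ in the Schwartz space, and $h_k=O(k^{-\infty})$ on $i[-\frac12,\frac12]$. So we may replace the multiplier of $U$ by the even function $h_k(r)e^{-itr}+h_k(-r)e^{itr}$. By the Selberg transform \cite{He}, the new operator has the kernel $\sum_\gamma K_0(d(z,\gamma w))\chi(\gamma)$, where $K_0$ vanishes for $\rho>t+1$ and
\[
K_0(\rho)=\frac1{2\pi}\int h(r/k)e^{-itr}\,\Phi_r(\rho)\,r\tanh(\pi r)\,dr+O(k^{-\infty}).
\]
The sum over $\gamma$ has $O(e^t)$ terms. The spherical function is
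\[
\Phi_r(\rho)=\frac1{2\pi}\int_0^{2\pi}(\cosh\rho+\sinh\rho\cos\vartheta)^{-\frac12+ir}d\vartheta
=2\,{\rm Re}\Big[\mathbf c(r)e^{(ir-\frac12)\rho}\big(1+O(e^{-2\rho})\big)\Big].
\]
The second form holds uniformly for $r,\rho\ge1$, and $\mathbf c(r)=\pi^{-1/2}\Gamma(ir)/\Gamma(\frac12+ir)$ is a classical symbol with leading term $e^{-i\pi/4}(\pi r)^{-1/2}$.

For $\rho\le t-\varepsilon_0/4$, the first form and integration by parts in $r$ give $K_0=O(k^{-\infty})$. For larger $\rho$ we use the second form. Its error term changes the kernel on $Y$ by $O(e^t\cdot k^{3/2}e^{-5t/2})=O(k^{-3/4})$. The term with phase $e^{-ir(\rho+t)}$ is $O(k^{-\infty})$, and so is the term with phase $e^{ir(\rho-t)}$ if $|\rho-t|\ge\varepsilon_0/4$. The constant $e^{-i\pi/4}$ cancels in $C_k(t)$. Hence we may replace $K_0$ by
\[
k^{3/2}e^{-t/2}\int e^{ik\lambda(\rho-t)}\alpha_0(\rho,\lambda)\,d\lambda,
\]
where $\alpha_0$ is bounded in $C^\infty$, is supported in $|\rho-t|\le\varepsilon_0/2$, and $\alpha_0(t,\cdot)=\mu+O(1/k)$.

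Apply $A_1$ to this function in $z$, and $A_2$ to its complex conjugate in $w$. Move $\xi_j$ to a fixed vector by an element of $G$. The conjugated operator depends smoothly on $\xi_j\in X$. Near the fixed base point, the distance function minus $\rho$ has unit gradient and is bounded in $C^\infty$, jointly in the point and in $\rho\ge2$. The expansion of a pseudodifferential operator applied to an oscillating function \cite{Ho} therefore gives \eqref{Kj} with the stated properties, since $\xi_1=\nabla_z\rho$ and $\xi_2=-\nabla_w\rho$.

With a fundamental domain $\mathcal F$, the trace is now
\[
\sum_{\gamma,\gamma'}\tr\chi(\gamma\gamma')\int_{\mathcal F}\int_{\mathcal F}K_1(z,\gamma w)K_2(\gamma'z,w)\,dw\,dz .
\]
Put $\delta=\gamma\gamma'$ and unfold the integral over $w$. Then group the $\delta$ into conjugacy classes and unfold the integral over $z$.
\end{proof}

Write $\sigma=k(\rho-t)$, $\phi_1=\phi$ and $\phi_2=\bar\phi$. Integration by parts in $\lambda$ yields
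\begin{equation}\label{Kj2}
K_j=k^{3/2}e^{-t/2}\big[\phi_j(\sigma)f_j(\xi_j)+k^{-1}\varrho_j(\xi_j,\sigma)\big],\qquad
\|\varrho_j(\cdot,\sigma)\|=O(\br\sigma^{-\infty}).
\end{equation}

\begin{lemma}[Diagonal term]\label{diag}
$nI(e)=N_k\Ccl(t)+O(k^{1-\kappa/2})$.
\end{lemma}

\begin{proof}
In the coordinates $\xi_2=x$, $\xi_1=\varphi_\rho x$ we have $dz\,dw=2\pi|Y|\sinh\rho\,dm(x)\,d\rho$. Insert \eqref{Kj2}. The product of the two remainders contributes $O(1)$. Since $f_1,f_2$ have mean zero, the mixed terms contribute $O(ke^{-\kappa t/2})$ by \eqref{mix}. Applying \eqref{mix} to $\Ccl$ and its derivative gives $2e^{-t}\sinh\rho\;\Ccl(\rho)=\Ccl(t)+O(\br\sigma k^{-1}e^{-\kappa t/2})$ for $|\rho-t|\le\varepsilon_0$. The main term is thus $\pi|Y|k^2\|\phi\|_2^2\,\Ccl(t)$, and $\|\phi\|_2^2=\frac1{2\pi^2}\int h^2\lambda\,d\lambda$.
\end{proof}

\subsection{Length differences and encounters}

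Fix $\delta\ne e$. In its Fermi coordinates write $z=(u,p)$ and $w=(v,p')$ with $p'=p+\ell/2+\zeta/k$. The two trajectories have the lengths
\[
\rho_1=d(z,w)=\rho(\ell/2+\zeta/k),\qquad\rho_2=d(\delta z,w)=\rho(\ell/2-\zeta/k),
\]
where
\begin{equation}\label{rho}
\cosh\rho(\vartheta)=\cosh u\cosh v\,(\cosh\vartheta-\tanh u\tanh v).
\end{equation}
In particular the lengths agree exactly when $\zeta=0$. Put $\sigma_j=k(\rho_j-t)$ and $\sigma=k(\rho(\ell/2)-t)$. Then
\begin{equation}\label{IJ}
\frac{I(\delta)}k=k\iint e^{-t}\cosh u\cosh v\;J(u,v)\,du\,dv,\qquad
J=k^{-3}e^t\int_0^{\ell_0}\!\!\int_\R K_1K_2\,d\zeta\,dp .
\end{equation}
The next lemma says that both endpoints must be at distance about $\ln k$ or more from the axis. This is the origin of the time $2\ln k$.

\begin{lemma}\label{loc}
Where $K_1K_2\ne0$ we have $|u|+|v|=t-\ell/2+O(1)$ and
\begin{equation}\label{sig}
|\sigma_1|+|\sigma_2|\ge c(|\sigma|+|\zeta|).
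\end{equation}
Moreover $|J(u,v)|\le C_N\,\ell_0\br\sigma^{-2}\big(e^{\min(|u|,|v|)}/k\big)^N$ for every integer $N\ge0$.
\end{lemma}

\begin{proof}
The function $\rho(\vartheta)$ is even, and for $\vartheta>0$
\[
\rho'(\vartheta)=\coth\rho\;\frac{\sinh\vartheta}{\cosh\vartheta-\tanh u\tanh v}\ge\tanh(\vartheta/2).
\]
Hence $|\rho_1-\rho_2|\ge\min(|\zeta|/k,\ell/2)\tanh(\ell/4)$. On the support $|\rho_1-\rho_2|\le2\varepsilon_0$, so $|\zeta|/k<\ell_*/4$. Only values $\vartheta\ge\ell_*/4$ with $\rho\ge1$ occur. There $\rho'\asymp1$, and all higher derivatives are bounded. Since $\sigma$ lies between $\sigma_1$ and $\sigma_2$, we obtain \eqref{sig}, and \eqref{rho} gives the first claim.

Insert \eqref{Kj} into $J$. The phase $\lambda_1\sigma_1-\lambda_2\sigma_2$ has the $\zeta$-derivative
\[
\lambda_1\rho'(\ell/2+\zeta/k)+\lambda_2\rho'(\ell/2-\zeta/k)\asymp1,
\]
and the $i$-th derivative of this expression is $O(k^{-i})$. The integrand is invariant under a simultaneous shift of $p$ and $p'$ by $\ell_0$. So in the $\zeta$-integration we may hold either $p$ or $p'$ fixed, and we choose to move the point which is closer to the axis. It travels along a curve of constant geodesic curvature at most $1$, with speed at most $e^{\min(|u|,|v|)}/k$. The maps $\xi_1,\xi_2,\rho$ have bounded covariant derivatives of all positive orders on $\{d(z,w)\ge1\}$. Thus every integration by parts in $\zeta$ gains a factor $e^{\min(|u|,|v|)}/k$.

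After $N$ such steps, integrate by parts four times in each $\lambda_j$. This gains $\br{\sigma_1}^{-4}\br{\sigma_2}^{-4}\le C\br\sigma^{-2}\br\zeta^{-2}$, and the bound follows.
\end{proof}

Only classes with $\ell\le2t+O(1)$ occur. By lemma \ref{loc}, the region $\min(|u|,|v|)\le\frac12\ln k$ therefore contributes $O(k^{-\infty})$ in total. The rest consists of four quadrants. We label them by the sign $\pm$ of $u$ and by the square root $M$ of $\delta$ with $\epsilon={\rm sign}(uv)$. In a quadrant $\tanh u\tanh v=\epsilon+O(1/k)$, and \eqref{rho} gives
\begin{equation}\label{grad}
\partial\rho/\partial|u|=1+O(1/k),\qquad\partial\rho/\partial|v|=1+O(1/k).
\end{equation}
So $\tau=|u|-|v|$ and $\sigma$ are coordinates there, with $k\,du\,dv=(\frac12+O(1/k))\,d\tau\,d\sigma$. Let $\J_k(M,\pm,\tau,\sigma)$ be the integrand of \eqref{IJ} in these coordinates, extended by zero. Lemmas \ref{kernel} and \ref{diag} give
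\begin{equation}\label{DJ}
\D_k(s)=\sum_{\{\delta\}\ne\{e\}}\tr\chi(\delta)\sum_{M^2=\delta}\sum_\pm\iint\J_k\,d\tau\,d\sigma+O(k^{-\kappa/2}).
\end{equation}
Since $\min(|u|,|v|)=\frac12(t-\ell/2-|\tau|)+O(1)$, lemma \ref{loc} with $N=4$ shows that
\begin{equation}\label{dom}
|\J_k|\le C\ell_0\,e^{2s-3\ell/2-2|\tau|}\br\sigma^{-2}.
\end{equation}
This majorant is integrable, and summable by \eqref{pgt}. To describe the limit of $\J_k$, put
\[
\Theta_M(\tau,\eta)=\int f_1(x_1\,a_{\tau/2}c_\eta a_{\tau/2})\,f_2(\iota x_2)\,dm_M(x_1,x_2).
\]
Note that $\Theta_M=0$ if $M\notin\Lambda$.

\begin{lemma}\label{point}
Let $Q=e^{|s|+\ell+|\tau|}\br\sigma\le k^{1/2}$ and $y=(\Gamma x_\pm,\Gamma Mx_\pm)$. Then
\[
|\J_k-\J_\infty|\le CQ^C\Big(k^{-1/4}+\sup_{R\ge\frac12\ln k}E(y,R)^{1/2}\Big),
\]
where
\[
\J_\infty=\frac{\ell_0}{8S^2}\int_\R\phi\Big(\sigma+\frac TS\zeta\Big)\,\bar\phi\Big(\sigma-\frac TS\zeta\Big)\,\Theta_M\Big(\tau,\mp\frac{e^{s/2}\zeta}{2S}\Big)d\zeta .
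\]
\end{lemma}

\begin{proof}
The bound on $Q$ ensures that $(\tau,\sigma)$ corresponds to a point of the quadrant. By \eqref{Kj2} and \eqref{sig}, both integrands are $O(\br\zeta^{-\infty})$. We may thus restrict to $|\zeta|\le k^c$ with $c$ as small as we please. Write $\approx$ for equality up to $O((Q\br\zeta)^Ck^{-1/2})$. Since $\cosh(\ell/2)-\epsilon=2S^2$ and $\sinh(\ell/2)=2ST$, formula \eqref{rho} gives
\[
e^{-t}\cosh u\cosh v\approx\frac1{4S^2},\qquad
\frac{e^{(|u|+|v|)/2}}k\approx\frac{e^{s/2}}S,\qquad
\sigma_1\approx\sigma+\frac TS\zeta,\qquad\sigma_2\approx\sigma-\frac TS\zeta .
\]
The gradients of the distance are unit vectors, so \eqref{grad} implies $\xi_1\approx\n(z)$ and $\xi_2\approx\iota\n(w)$. Now $w=M(\epsilon v,p+\zeta/k)$, and $\epsilon v$ has the sign of $u$. By \eqref{normal},
\[
\n(w)=M\big(\n(z)\,a_{-|u|}e_{\pm\zeta/k}\,a_{|v|}\big).
\]
With $\eta=e^{s/2}\zeta/(2S)$ we have
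\[
a_{-|u|}e_{\pm\zeta/k}\,a_{|v|}\approx g:=\mat{e^{-\tau/2}}0{\pm\eta}{e^{\tau/2}}=(a_{\tau/2}c_{\mp\eta}a_{\tau/2})^{-1}.
\]
Therefore
\[
f_1(\xi_1)f_2(\xi_2)\approx F(y\,e_{\pm p}\,a_{|u|}),\qquad F(x_1,x_2)=f_1(x_1)f_2(\iota(x_2g^\epsilon)).
\]
Here $\|F\|\le C(Q\br\zeta)^C$, and $m_M(F)=\Theta_M(\tau,\mp\eta)$ by invariance. The numbers $\sigma_1,\sigma_2$ do not depend on $p$. Insert \eqref{Kj2} into $J$ and evaluate the integral over $p$ by lemma \ref{curves}.
\end{proof}

\subsection{The off-diagonal sum}

For $\omega>0$ define
\[
W_M(\omega)=\int_\R\Big(\int_\R\Theta_M(\tau,\eta)\,\omega q(\omega\eta)\,d\eta\Big)d\tau .
\]

\begin{theorem}[The first quantum correction]\label{thmA}
For every compact hyperbolic surface $Y=\Gamma\backslash\Hy$ and all $\chi,A_1,A_2,h$, the function $\D_k(s)$ converges as $k\to\infty$, locally uniformly in $s\in\R$, to
\begin{equation}\label{W}
\W(s)=\sum_{\{M\}}\frac{\ell_0(M^2)\,\tr\chi(M^2)}{\sinh(\ell(M^2)/2)}\;W_M\big(2e^{-s/2}\tr M\big).
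\end{equation}
The sum runs over the $\Gamma$-conjugacy classes of elements $M\in\Lambda$ with $M^2\in\Gamma\setminus\{e\}$. It converges absolutely, and $|\W(s)|\le Ce^{2s}$.
\end{theorem}

\begin{proof}
Let $s_k\to s$. By lemma \ref{point} and theorem \ref{shah}, $\J_k$ at $s_k$ tends pointwise to $\J_\infty$ at $s$. Hence $\J_\infty$ also satisfies \eqref{dom}, and we can pass to the limit in \eqref{DJ} by dominated convergence. The terms with $M\notin\Lambda$ vanish. For the others, Plancherel's formula gives
\[
\int\phi(\sigma+a)\bar\phi(\sigma-a)\,d\sigma=\frac1{2\pi^2}\int h(\lambda)^2\lambda\,e^{2i\lambda a}\,d\lambda .
\]
The sum of this expression at $a$ and $-a$ is $8q(2a)$. Replace $\zeta$ by $-\zeta$ for the upper sign, and substitute $\eta=e^{s/2}\zeta/(2S)$. Then $2T\zeta/S=\omega\eta$ with $\omega=4Te^{-s/2}$, and $d\zeta=\frac S{2T}\,\omega\,d\eta$. Therefore
\[
\sum_\pm\iint\J_\infty\,d\sigma\,d\tau=\frac{\ell_0}{2ST}\,W_M(\omega)=\frac{\ell_0}{\sinh(\ell/2)}\,W_M(2e^{-s/2}\tr M).
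\]
The remaining statements follow from \eqref{dom}.
\end{proof}

\begin{remark}[Sieber-Richter pairs]
Let $M=\beta\in\Gamma$, so that $\delta=\beta^2$. On $Y$, both trajectories approach the closed geodesic $\beta$ along a perpendicular of length $\ln k+O(1)$. They go once around $\beta$ in opposite directions, and then run back along the same perpendicular, up to a bounded deviation at the far end. The stretch traversed twice is an antiparallel $2$-encounter. Thus the terms $M\in\Gamma$ of \eqref{W} are the Sieber-Richter pairs. This agrees with the description of periodic partners in \cite{HK} by the words $\gamma_1\gamma_2$ and $\gamma_1\gamma_2^{-1}$, which differ by the square $\gamma_2^2$.
\end{remark}

\subsection{The random matrix value}

For $M\in\Gamma$ the measure $m_M$ is the diagonal copy of $m$. We then write $\Theta$ and $W$ for $\Theta_M$ and $W_M$. The constant in \eqref{main} is $V=\int\Theta(\tau,0)\,d\tau$.

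\begin{lemma}\label{sumrule}
The function $W$ is continuous, $|W(\omega)|\le C\min(\omega^{\kappa/2},\omega^{-4})$, and
\[
\int_0^\infty W(\omega)\frac{d\omega}\omega=\frac{\|h\|_2^2}{8\pi}\,V .
\]
\end{lemma}

\begin{proof}
Let $w(\tau,\omega)$ be the inner integral in the definition of $W$. By \eqref{mix}, $|\Theta|\le C(e^{|\tau|/2}+|\eta|)^{-\kappa}$, so that $|w|\le Ce^{-\kappa|\tau|/4}\omega^{\kappa/2}$. Next,
\[
a_{\tau/2}c_\eta a_{\tau/2}=a_\tau c_{\eta e^{\tau/2}}=c_{\eta e^{-\tau/2}}a_\tau .
\]
Letting the derivatives fall on $f_1$ for $\tau\le0$ and on $f_2\circ\iota$ for $\tau\ge0$, we find $|\partial_\eta^4\Theta|\le Ce^{-2|\tau|}$. Since $h$ vanishes near $0$, the function $q$ is the fourth derivative of a Schwartz function. Hence $|w|\le Ce^{-2|\tau|}\omega^{-4}$. These two bounds prove the first two claims and allow us to integrate over $\omega$ first.

The function $q_1(\eta)=(8\pi^2\eta)^{-1}\int h(\lambda)^2\sin(\lambda\eta)\,d\lambda$ is a Schwartz function. It has integral $\|h\|_2^2/(8\pi)$, and $\partial_\omega[\omega q_1(\omega\eta)]=q(\omega\eta)$. Thus
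\[
\int_{\omega_1}^{\omega_2}w(\tau,\omega)\frac{d\omega}\omega=\Big[\int\Theta(\tau,\eta/\omega)\,q_1(\eta)\,d\eta\Big]_{\omega=\omega_1}^{\omega=\omega_2}.
\]
The bracket tends to $\Theta(\tau,0)\|h\|_2^2/(8\pi)$ as $\omega\to\infty$, and to $0$ as $\omega\to0$. Now integrate over $\tau$.
\end{proof}

\begin{theorem}[Weak localization]\label{thmB}
If $Y$ has no hidden symmetries, then only Sieber-Richter pairs contribute to \eqref{W}, and
\[
\lim_{s\to-\infty}\lim_{k\to\infty}\D_k(s)=0,\qquad
\lim_{s\to+\infty}\lim_{k\to\infty}\D_k(s)=\nu(\chi)\,\frac{\|h\|_2^2}{2\pi}\,V .
\]
\end{theorem}

\begin{proof}
The first limit is contained in theorem \ref{thmA}. As $\Lambda=\Gamma$, formula \eqref{W} reads
\[
\W(s)=\sum_{\{\beta\}\ne\{e\}}\frac{\ell_0(\beta)\tr\chi(\beta^2)}{\sinh\ell(\beta)}\;W\big(2e^{(\ell(\beta)-s)/2}(1+e^{-\ell(\beta)})\big).
\]
Place the mass $\ell_0(\beta)\tr\chi(\beta^2)/\sinh\ell(\beta)$ at the point $\ell(\beta)-s$. We have $\tr\chi(\beta^2)=\tr{\rm Sym}^2\chi(\beta)-\tr\wedge^2\chi(\beta)$. So by \eqref{pgt} these measures have uniformly bounded variation on unit intervals, and they converge vaguely to $2\nu(\chi)\,dL$ as $s\to\infty$. By lemma \ref{sumrule},
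\[
\W(s)\to2\nu(\chi)\int_\R W(2e^{L/2})\,dL=4\nu(\chi)\int_0^\infty W(\omega)\frac{d\omega}\omega=\nu(\chi)\frac{\|h\|_2^2}{2\pi}V .\qedhere
\]
\end{proof}

\subsection{Hidden symmetries}

\begin{theorem}[When Sieber-Richter pairs suffice]\label{thmC}
Let $\chi$ be trivial and $h\ne0$. The terms $M\in\Gamma$ of \eqref{W} give $\W(s)$ for all $s$ and all observables if and only if no $M\in\Lambda\setminus\Gamma$ satisfies $M^2\in\Gamma\setminus\{e\}$. This condition fails on every arithmetic surface.
\end{theorem}

\begin{proof}
One direction is theorem \ref{thmA}. Suppose that such $M$ exist, and let $\W'$ be their contribution to \eqref{W}. Write $\beta_M>0$ for the coefficient of $W_M$. Let $m'=\sum\beta_Mm_M$, summed over the finitely many classes $M\notin\Gamma$ of smallest trace. The projection of $m'$ to $Y\times Y$ is a non-zero measure carried by finitely many immersed surfaces, and its marginals are multiples of the area. It is therefore not a product measure. Hence $m'(f_1\otimes f_2)\ne0$ for some non-constant real eigenfunctions $f_1,f_2$ on $Y$. They have the same eigenvalue $\frac14+r^2>0$, since $f_1$ and $f_2\circ M$ are eigenfunctions on a finite cover. Let $A_j$ be multiplication by $f_j$.

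Averaging over the rotations $d_\vartheta$ gives
\[
\Theta_M(\tau,\eta)=m_M(f_1\otimes f_2)\,\Phi_r\big(d(i,a_{\tau/2}c_\eta a_{\tau/2}i)\big).
\]
Thus $W_M=m_M(f_1\otimes f_2)\,W^r$, where $W^r$ is the function $W$ for two equal normalized eigenfunctions. By lemma \ref{sumrule} we have $W^r\not\equiv0$, because of the classical formula
\[
\int_\R\Phi_r(\tau)\,d\tau=\frac1{2\pi}\prod_\pm\frac{\Gamma(\frac14\pm\frac{ir}2)^2}{\Gamma(\frac12\pm ir)}\ne0 .
\]
For $2<{\rm Re}\,z<4$, the Mellin transform of $\W'$ in the variable $2e^{-s/2}$ converges absolutely and equals
\[
\int_0^\infty W^r(\omega)\,\omega^{z-1}d\omega\;\cdot\sum_{\{M\},\ M\notin\Gamma}\beta_M\,m_M(f_1\otimes f_2)\,(\tr M)^{-z}.
\]
The Dirichlet series has the leading coefficient $m'(f_1\otimes f_2)\ne0$. So neither holomorphic factor vanishes identically, and $\W'\not\equiv0$.

If $\Gamma$ is arithmetic, a subgroup of finite index lies in a quaternion algebra whose invertible elements commensurate $\Gamma$; see \cite[Ch.~8]{MR}. For $\delta\ne e$ in this subgroup, the square root $\delta-{\rm Id}$ belongs to $\Lambda$. It reverses orientation, so it is not in $\Gamma$.
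\end{proof}

\subsection{Longer times}

To let $s$ grow with $k$ we need a rate in theorem \ref{shah}. The polynomial rates of \cite{LMW} require lattices with algebraic entries. For almost every surface we obtain a rate in a different way: a deformation of the surface moves the two components of $yc_ua_R$ along their unstable horocycles at different speeds.

Fix a surface $Y_0$ without hidden symmetries. Let $B$ be a small cube around it in Fenchel-Nielsen coordinates, and let $\theta$ be one of the length coordinates. We identify the unit tangent bundles of all surfaces near $B$ with one Riemannian manifold $X$, on which the action of $G$ depends smoothly on the parameter. Constants are uniform on $B$. Using the action, we identify tangent vectors of $X$ with traceless matrices, and we call the lower left entry the \emph{unstable component}.

\begin{lemma}\label{lin}
Let $x(\theta)$ be a curve in $X$ whose first two derivatives are bounded by $H\ge1$. For $|u|\le2$ put $x_R(\theta,u)=x(\theta)c_ua_R$, using the action at $\theta$. Then the unstable component of $e^{-R}\partial_\theta x_R$ converges uniformly to a function $v(\theta,u)=O(H)$, the \emph{speed} of the curve. For $|u|\le1$, large $R$, $1\le D\le e^{R/2}$ and $|\sigma_1|,|\sigma_2|\le D$,
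\[
\dist\Big(x_R(\theta+e^{-R}\sigma_1,u+e^{-R}\sigma_2),\ x_R(\theta,u)\,c_{\sigma_1v(\theta,u)+\sigma_2}\Big)\le C(HD)^2e^{-cR}.
\]
\end{lemma}

\begin{proof}
For $0\le r\le1$ we have $\partial_\theta x_{R+r}=\Ad(a_{-r})\partial_\theta x_R+O(1)$. By iteration, for every $r\ge0$ the unstable component of $\partial_\theta x_r$ is $e^rv+O(1)$, and the other components are $O(H+r)$. The same recursion shows that $(\theta,x)\mapsto xa_r$ has Lipschitz constant $O(e^r)$. The vector $\partial_ux_r$ is purely unstable with component $e^r$. The second derivatives of $x_r$ are $O(H^2e^{C_1r})$ for some $C_1\ge2$. By Taylor's formula, the shifted point $x_r$ lies within
\[
O\big((H+r)De^{-R}+H^2D^2e^{C_1r-2R}\big)
\]
of $x_r(\theta,u)\,c_{e^{r-R}(\sigma_1v+\sigma_2)}$. The two parameters differ by at most $De^{-R}$. Apply $a_{R-r}$, which multiplies the error by $O(e^{R-r})$, and take $r=R/(C_1+1)$.
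\end{proof}

Let $\psi_x(u)$ be the speed of the constant curve $x$. It is continuous in $x$, $u$ and the parameter. Write $\equiv$ for equality modulo the space $\mathcal P$ of polynomials in $u$ of degree at most two. The speed of a general curve is $\equiv\psi_{x(\theta)}$, because the difference is the unstable component of $\Ad(c_{-u})x'(\theta)$. For $y=(x_1,x_2)$ put $\psi_y(u)=\psi_{x_1}(u)-\epsilon\psi_{x_2}(\epsilon u)$. From $c_{u_0+e^{-r}u}\,a_{r+R}=c_{u_0}a_r\,c_ua_R$ we obtain
\begin{equation}\label{cov}
e^r\psi_y(u_0+e^{-r}u)\equiv\psi_{yc_{u_0}a_r}(u),
\end{equation}
and the same relation holds for $\psi_x$. Put $\mathsf d(y)=\min(1,\dist(x_1,x_2))$ for $\epsilon=1$, and $\mathsf d(y)=1$ for $\epsilon=-1$.

The next lemma is a non-concentration estimate in the spirit of \cite{Do}. Its proof uses a Margulis function, as in \cite{EMM}.

\begin{lemma}\label{small}
If $B$ is small enough, there is $\alpha>0$ such that for all $y$ with $\mathsf d(y)>0$, all $P\in\mathcal P$ and all $\varepsilon>0$,
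\[
\big|\{u\in[-1,1]:|\psi_y(u)-P(u)|\le\varepsilon\}\big|\le C\varepsilon^\alpha/\mathsf d(y).
\]
\end{lemma}

\begin{proof}
By \eqref{cov} it suffices to treat $u\in[0,1]$.

\emph{Step 1: at $Y_0$, if $\mathsf d(y)>0$ then $\psi_y\not\equiv0$ on $[0,1]$.} Suppose otherwise. By \eqref{cov}, the relation $\psi\equiv0$ on $[0,1]$ then holds at all points $yc_{u_0}a_r$ with $0\le u_0\le\frac12$ and $r\ge1$. Since $\Lambda=\Gamma$, these points are dense in $X\times X$ by theorem \ref{shah}. By continuity, all functions $\psi_x$ agree modulo $\mathcal P$ on $[0,1]$. By \eqref{cov} with $r=0$, their common distributional third derivative is translation invariant, hence constant. So every speed is a polynomial on $[0,1]$.

Now let $x(\theta)$ lie on the closed geodesic of length $\theta$, and let $L$ be the value of $\theta$ at $Y_0$. Since $x(\theta)a_\theta=x(\theta)$,
\[
x(\theta)\,c_{e^{-L}u}\,a_{L+R}=x(\theta)\,c_{ue^{\theta-L}}\,a_{R+L-\theta}.
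\]
Differentiating at $\theta=L$ gives $e^Lv(e^{-L}u)=v(u)+u$. Comparison of the linear terms shows that $v$ is not a polynomial on $[0,1]$, a contradiction.

\emph{Step 2: a Margulis function.} For an integer $K$ put $y_j=yc_{j/K}a_{\ln K}$, $0\le j<K$, and let $\Omega_0=\mathsf d^{-1/8}$. We claim that there are $K_0,C_0$ such that
\begin{equation}\label{marg}
\frac1K\sum_j\Omega_0(y_j)\le\frac12\Omega_0(y)+2C_0\qquad\text{for }K=K_0,K_0^2,\dots
\end{equation}
By iteration, it is enough to prove this for $K=K_0$ with $C_0$ in place of $2C_0$. By compactness we need only consider $\epsilon=1$ and $y=(x,x\exp Z)$ with $Z$ small in terms of $K$. The displacement at $y_j$ is $\Ad(a_{-\ln K}c_{-j/K})Z$, which has norm at least $c|Z|/K$. Its unstable component is $KP_Z(j/K)$, where $P_Z\in\mathcal P$ has norm $\asymp|Z|$. We have $|P_Z(j/K)|\ge K^{-1/2}|Z|$ for all but $O(K^{3/4})$ indices. The average in \eqref{marg} is therefore at most $C(K^{-1/16}+K^{-1/8})\Omega_0(y)$, which proves the claim.

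\emph{Step 3: iteration.} The set $\mathcal K=\{\Omega_0\le8C_0\}$ is compact. By step 1, after shrinking $B$ there is $\varepsilon_1>0$ such that $\sup_{[0,1]}|\psi_y-P|\ge2\varepsilon_1$ for all parameters, all $y\in\mathcal K$ and all $P\in\mathcal P$. Consequently there is a fixed power $K$ of $K_0$ such that $|\psi_y-P|>\varepsilon_1$ on at least one whole interval $[\frac jK,\frac{j+1}K]$. For bounded $P$ this follows from equicontinuity, and for large $P$ from the boundedness of $\psi_y$.

Put $\Omega=1+\Omega_0/(4C_0K)$. Let $\sum'$ omit one such index $j$ if $y\in\mathcal K$, and none otherwise. By \eqref{marg}, the quantity $\frac1K\sum'\Omega(y_j)$ is at most $1-\frac1{2K}+\frac12(\Omega(y)-1)$ for $y\in\mathcal K$. For $y\notin\mathcal K$ it is at most $1+\frac34(\Omega(y)-1)$, and then $\Omega(y)-1\ge2/K$. In both cases
\[
\frac1K{\sum_j}'\,\Omega(y_j)\le\vartheta\,\Omega(y),\qquad\vartheta=1-\frac1{2K+4}.
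\]
Let $\mathsf p(y,\varepsilon)$ be the supremum over $P$ of the measure of $\{u\in[0,1]:|\psi_y-P|\le\varepsilon\}$. For $\varepsilon\le\varepsilon_1$ and each $P$, this measure is at most $\frac1K\sum'\mathsf p(y_j,K\varepsilon)$ by \eqref{cov}. Induction on $N$ gives $\mathsf p(y,\varepsilon_1K^{-N})\le\vartheta^N\Omega(y)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{avg}
Let $y\in X\times X$ depend smoothly on the parameter near $B$. Suppose that its first two $\theta$-derivatives are bounded by $H\ge1$ and that $\mathsf d(y)\ge1/H$. Then $\int_BE(y,R)\le CH^2e^{-cR}$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large. By lemma \ref{generic}, the limit measure in the definition of $E$ is $m\otimes m$ for almost every parameter. Fix $F$ with $\|F\|\le1$, take $1\le D_0\le D\le e^{R/2}$, and put
\[
F^*(y')=\Big|\frac1{D_0}\int_0^{D_0}F(y'c_\sigma)\,d\sigma-(m\otimes m)(F)\Big| .
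\]
This function has Lipschitz constant $O(D_0^C)$ in $(\theta,y')$. Expanding its square and using the first estimate of \eqref{mix} in each factor gives $(m\otimes m)(F^*)\le CD_0^{-c}$. For every interval $I\subset[-1,1]$,
\[
\Big|\int_I\big(F(yc_ua_R)-(m\otimes m)(F)\big)du\Big|\le\int_{-1}^1F^*(yc_ua_R)\,du+O(D_0e^{-R}).
\]
Integrate the right side over $B$. Shift $(\theta,u)$ by $e^{-R}(\sigma_1,\sigma_2)$ and average over $(\sigma_1,\sigma_2)\in[0,D]^2$, at the cost $O(De^{-R})$. Write $yc_ua_R=(y_1,y_2)$. By lemma \ref{lin}, up to $O(D_0^C(HD)^2e^{-cR})$ the new integrand is the mean of $F^*(y_1c_{u_1},y_2c_{\epsilon u_2})$ over the parallelogram
\[
(u_1,u_2)=(\sigma_1v_1+\sigma_2,\ \sigma_1v_2+\sigma_2).
\]
Here $v_1,v_2=O(H)$ and $v_1-v_2\equiv\psi_y$.

By lemma \ref{small}, $|v_1-v_2|\ge D^{-1/2}$ outside a set of $u$ of measure $O(HD^{-\alpha/2})$. The parallelogram then has area at least $D^{3/2}$ and perimeter $O(HD)$. Up to a proportion $O(HD^{-1/4})$ it is a union of axis-parallel squares of side $D^{1/4}$. On each square, the second estimate of \eqref{mix}, used in both factors, shows that the mean is $(m\otimes m)(F^*)+O(D_0^CD^{-\kappa/4})$. The integral over $B$ is thus
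\[
O\big(D_0^{-c}+D_0^C(HD)^2e^{-cR}+HD^{-\alpha/2}+HD^{-1/4}+D_0^CD^{-\kappa/4}\big).
\]
Take for $D$ a small power of $e^R$, and for $D_0$ a small power of $D$. The bound becomes $O(H^2e^{-cR})$.

It remains to take the supremum over $F$. Up to $O(\varepsilon)$, every such $F$ is a combination with bounded coefficients of a fixed partition of unity, consisting of $O(\varepsilon^{-6})$ functions of norm $O(1/\varepsilon)$. Hence $\int_BE\le C(\varepsilon+\varepsilon^{-7}H^2e^{-cR})$, and we choose $\varepsilon=e^{-cR/8}$.
\end{proof}

\begin{theorem}[Weak localization at longer times]\label{thmD}
For Lebesgue almost every compact hyperbolic surface of genus $\mathsf g\ge3$ there is $\eta_0>0$ such that, for all $\chi,A_1,A_2,h$,
\[
\D_k(s)=\W(s)+O(k^{-\eta_0})\qquad\text{uniformly for }|s|\le\eta_0\ln k,
\]
and only Sieber-Richter pairs contribute to $\W$. In particular, \eqref{main} holds with $\nu=\nu(\chi)$ whenever $t-2\ln k\to\infty$ and $t\le(2+\eta_0)\ln k$.
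\end{theorem}

\begin{proof}
By lemma \ref{generic}, countably many cubes $B$ as above cover almost all of Teichm\"uller space. Fix one of them. The lengths $\ell(\delta)$ at different parameters in $B$ are uniformly comparable. Represent each class $\{\delta\}$ by a word of length $O(\ell)$, and choose $g_0$ so that $g_0i$ is the point of the axis nearest to $i$. Then $\delta$, $M$ and $x_\pm$ are $O(e^{C\ell})$, together with two derivatives in the parameter. So the points $y=(\Gamma x_\pm,\Gamma Mx_\pm)$ have first and second derivatives of size $O(e^{C\ell})$.

Whether $M$ lies in $\Gamma$ does not depend on the parameter. If it does, then $y$ lies on the diagonal, and $E(y,R)\le Ce^{-\kappa R}$ by \eqref{mix}. If it does not, then $\mathsf d(y)\ge e^{-C\ell}$ for a large $C$. For otherwise $\epsilon=1$, and some $\gamma\in\Gamma$ is so close to $M$ that $\gamma^2=\delta$ by discreteness, which forces $\gamma=M$. Thus lemma \ref{avg} applies with $H=e^{C\ell}$.

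For a large $C'$, the sum of $e^{-C'\ell+cR/2}E(y,R)$ over all these $y$ and all integers $R\ge1$ is therefore integrable over $B$, and hence finite almost everywhere. Also $E(y,R+r)\le CE(y,R)$ for $0\le r\le1$. So for almost every surface $Y$ in $B$,
\[
E(y,R)\le C_Y\,e^{C\ell-cR}\qquad\text{for all these $y$ and all }R\ge1 .
\]
Let $|s|\le\eta_0\ln k$. In \eqref{DJ}, and in the corresponding formula for $\W(s)$, restrict to $\ell\le6\eta_0\ln k$, $|\tau|\le6\eta_0\ln k$ and $\br\sigma\le k^{3\eta_0}$. By \eqref{dom} this costs $O(k^{-\eta_0})$. In the remaining range $Q\le k^{16\eta_0}$, and lemma \ref{point} bounds the total difference by $O(k^{C\eta_0-c})$. The exponents $C,c$ do not depend on $\chi,A_1,A_2,h$. For small $\eta_0$ this error is $O(k^{-\eta_0})$. The other statements follow from lemma \ref{generic} and theorem \ref{thmB}.
\end{proof}

\begin{thebibliography}{99}\small

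\bibitem{AL} I.L.~Aleiner, A.I.~Larkin: Divergence of classical trajectories and weak localization. Phys. Rev. B 54 (1996).
\bibitem{AZ} N.~Anantharaman, S.~Zelditch: Intertwining the geodesic flow and the Schr\"odinger group on hyperbolic surfaces. Math. Ann. 353 (2012).
\bibitem{Be} M.V.~Berry: Semiclassical theory of spectral rigidity. Proc. Roy. Soc. A 400 (1985).
\bibitem{BGGS} E.~Bogomolny, B.~Georgeot, M.-J.~Giannoni, C.~Schmit: Arithmetical chaos. Phys. Rep. 291 (1997).
\bibitem{BSZ} J.~Bourgain, P.~Sarnak, T.~Ziegler: Disjointness of Moebius from horocycle flows. Dev. Math. 28, Springer 2013.
\bibitem{BP} O.~Bouverot-Dupuis et al.: Random matrix universality in dynamical correlation functions at late times. arXiv:2407.12103.
\bibitem{Bu} M.~Burger: Horocycle flow on geometrically finite surfaces. Duke Math. J. 61 (1990).
\bibitem{Do} D.~Dolgopyat: On decay of correlations in Anosov flows. Ann. of Math. 147 (1998).
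\bibitem{DJ} S.~Dyatlov, L.~Jin: Semiclassical measures on hyperbolic surfaces have full support. Acta Math. 220 (2018).
\bibitem{EF} B.~Eckhardt et al.: Approach to ergodicity in quantum wave functions. Phys. Rev. E 52 (1995).
\bibitem{EMM} A.~Eskin, G.~Margulis, S.~Mozes: Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. Ann. of Math. 147 (1998).
\bibitem{GH} A.~Gansemer, A.~Hassell: Geodesic flow and decay of traces on hyperbolic surfaces. arXiv:2402.00230.
\bibitem{GW} B.~Gutkin, D.~Waltner, M.~Guti\'errez, J.~Kuipers, K.~Richter: Quantum corrections to fidelity decay in chaotic systems. arXiv:0911.0823.
\bibitem{Han} X.~Han: Schr\"odinger group along the horocycles and Egorov's theorem on compact hyperbolic surfaces. arXiv:2611.04131.
\bibitem{He} D.~Hejhal: The Selberg Trace Formula for PSL(2,$\R$), I and II. Lecture Notes in Math. 548 and 1001, Springer.
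\bibitem{Ho} L.~H\"ormander: Pseudo-differential operators. Comm. Pure Appl. Math. 18 (1965).
\bibitem{HK} H.M.~Huynh, M.~Kunze: Partner orbits and action differences on compact factors of the hyperbolic plane. Part I: Sieber-Richter pairs. arXiv:1501.04285.
\bibitem{LMW} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang: Effective equidistribution for some one parameter unipotent flows. arXiv:2211.11099.
\bibitem{LS} W.~Luo, P.~Sarnak: Quantum variance for Hecke eigenforms. Ann. Sci. \'Ec. Norm. Sup. 37 (2004).
\bibitem{MR} C.~Maclachlan, A.~Reid: The Arithmetic of Hyperbolic 3-Manifolds. Springer 2003.
\bibitem{Ma} G.~Margulis: Discrete Subgroups of Semisimple Lie Groups. Springer 1991.
\bibitem{Mu} S.~M\"uller, S.~Heusler, P.~Braun, F.~Haake, A.~Altland: Periodic-orbit theory of universality in quantum chaos. Phys. Rev. E 72 (2005).
\bibitem{Na} F.~Naud: Random covers of compact surfaces and smooth linear spectral statistics. arXiv:2209.07941.
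\bibitem{Ra1} M.~Ratner: The rate of mixing for geodesic and horocycle flows. Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{Ra2} M.~Ratner: Raghunathan's topological conjecture and distributions of unipotent flows. Duke Math. J. 63 (1991).
\bibitem{RS} K.~Richter, M.~Sieber: Semiclassical theory of chaotic quantum transport. Phys. Rev. Lett. 89 (2002).
\bibitem{Ru} Z.~Rudnick: GOE statistics on the moduli space of surfaces of large genus. Geom. Funct. Anal. 33 (2023).
\bibitem{Sh} N.~Shah: Limit distributions of expanding translates of certain orbits on homogeneous spaces. Proc. Indian Acad. Sci. Math. Sci. 106 (1996), 105--125.
\bibitem{SR} M.~Sieber, K.~Richter: Correlations between periodic orbits and their r\^ole in spectral statistics. Phys. Scripta T90 (2001).
\bibitem{Th} W.~Thurston: The Geometry and Topology of Three-Manifolds. Princeton lecture notes.
\bibitem{Yan} C.~Yan: Crosscap contribution to late-time two-point correlators. arXiv:2203.14436.

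\end{thebibliography}

\end{document}
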